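\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\ext}{le}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\SP}{\#\m athsf{P}}
\renewcommand{\SP}{\#\mathsf{P}}
\newcommand{\derand}{\mathsf{prBPP}=\mathsf{prP}}

\begin{document}

\title{Efficient injections for Stanley's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether inequalities between linear extension numbers can be witnessed by efficient injections. Stanley proved that the number $N_a$ of linear extensions placing a given element in position $a$ satisfies $N_a^2\ge N_{a-1}N_{a+1}$, and Pak conjectured that the difference of the two sides is not in $\SP$. We show that the inequality is witnessed by an injection which polynomial-size circuits can compute and invert. Under the standard derandomization hypothesis $\derand$, the injection runs in polynomial time and the conjecture is false. The same is true when one more element is held in a fixed position, and a theorem of Chan and Pak rules out fixing two. The main ingredient is an unconditional stability theorem, which determines the difference up to a polynomial factor.
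\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

\subsection{Background and main question}

Let $\ext(P)$ denote the number of linear extensions of a finite poset $P$. Kravitz and Sah \cite{KS} used continued fractions to show that every integer $m\ge3$ equals $\ext(P)$ for a width-$2$ poset with $O(\log m\log\log m)$ elements; see \cite{CPcf,Shk} for later developments. Two posets can therefore have the same linear extension number for no structural reason. Chan and Pak \cite{CPaf} used this construction to limit what combinatorial arguments can say about the following classical inequality.

Let $P$ have $n$ elements. Suppose that $k\ge0$ of them are \textit{pinned}, meaning that each has a prescribed position. For an unpinned element $x$, let $\cN_b$ be the set of linear extensions that respect the pins and have $x$ in position $b$, and let $N_b=|\cN_b|$. Stanley \cite{Sta} deduced from the Alexandrov--Fenchel inequality that the \textit{defect}
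\[
\Delta=N_a^2-N_{a-1}N_{a+1}
\]
is nonnegative whenever no element is pinned at position $a$. We always assume this about $a$.

One would like to explain this inequality by an injection
\[
\cN_{a+1}\times\cN_{a-1}\longrightarrow\cN_a\times\cN_a.
\]
If such a map can be computed and inverted in polynomial time, then $\Delta$ counts the easily recognized pairs outside of its image. In other words, $\Delta$ lies in the class $\SP$, which is the usual formal meaning of a combinatorial interpretation \cite{IP,Pak}.

Pak \cite{Pak} conjectured that $\Delta\notin\SP$ already for $k=0$. Chan and Pak \cite{CPaf} proved that $\Delta\notin\SP$ for each $k\ge2$ unless the polynomial hierarchy collapses. Their argument shows that it is hard to decide whether $\Delta=0$. It cannot extend to $k\le1$, where the equality cases are easy to recognize \cite{SvH,MS,CPaf}. In this paper, we treat these two remaining cases, and the answer is the opposite of the conjectured one.

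\subsection{Main results}

Let $V_\xi$ and $W_\xi$ be sets of words that depend on an instance $\xi$ of bit length $|\xi|$. We say that $V_\xi$ \textit{embeds efficiently} in $W_\xi$ if both of the following hold.
\begin{enumerate}
\item There is a polynomial-time algorithm that uses an auxiliary string $r$ of length polynomial in $L=|\xi|$. For all but a $2^{-L}$ fraction of the strings $r$, and simultaneously for all instances of length $L$, it evaluates an injection $V_\xi\to W_\xi$, recognizes its image, and evaluates its inverse.
\item If $\derand$, then there is such an algorithm with no auxiliary string.
\end{enumerate}
The hypothesis $\derand$ says that every promise problem solvable in randomized polynomial time is solvable in deterministic polynomial time. It holds if some problem decidable in time $2^{O(n)}$ requires circuits of size $2^{\Omega(n)}$ \cite{IW}. Fixing one good string in (1) gives polynomial-size circuits without any hypothesis. We write $\SP/\mathrm{poly}$ for the version of $\SP$ in which witnesses are checked by such circuits.

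\begin{theorem}[Injections for Stanley's inequality]\label{thm:main}
For $k\le1$, the set $\cN_{a+1}\times\cN_{a-1}$ embeds efficiently in $\cN_a\times\cN_a$. In particular, $\Delta\in\SP/\mathrm{poly}$, and $\Delta\in\SP$ if $\derand$.
\end{theorem}

Thus, if $\derand$ and the polynomial hierarchy does not collapse, then the defect has a combinatorial interpretation exactly when $k\le1$. We emphasize that we do not prove $\Delta\in\SP$ unconditionally.

The injection handles many pairs in the obvious way. Say that $x$ can \textit{advance} in $\sigma\in\cN_b$ if exchanging it with the next entry gives a member of $\cN_{b+1}$. Define \textit{retreating} in the same way with the previous entry. A pair $(\sigma,\tau)\in\cN_{a+1}\times\cN_{a-1}$ is \textit{free} if $x$ can retreat in $\sigma$ and advance in $\tau$. A pair $(\sigma,\tau)\in\cN_a\times\cN_a$ is \textit{free} if $x$ can advance in $\sigma$ and retreat in $\tau$. All other pairs are \textit{blocked}.

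Let $F$ and $G$ be the numbers of blocked pairs in $\cN_{a+1}\times\cN_{a-1}$ and in $\cN_a\times\cN_a$, respectively. The two sets of free pairs are in bijection, so $\Delta=G-F$. Our key result is that this difference involves little cancellation.

\begin{theorem}[Stability]\label{thm:stability}
For $k\le1$, we have $\Delta\le G\le34(n+1)^{13}\Delta$.
\end{theorem}

In particular, $\Delta=0$ exactly when there are no blocked pairs, which recovers the known equality cases. The bound is linear in $G$ even when $G/N_a^2$ is exponentially small, and our application needs this. For $k=2$, one can have $\Delta=0<G$; see \cite{MS}.

The closest earlier work is that of Virtanen \cite{Vir}, who proved a strengthening of the $k=0$ case of Stanley's inequality by a coupling based on Fishburn's inequality \cite{Fis}. That coupling can also be used to obtain the $k=0$ case of Theorem~\ref{thm:stability}. Our proof starts from Fishburn's inequality as well, but it uses an electrical flow to bound $\Delta$ below by a sum of squares.

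Theorem~\ref{thm:stability} says that $G$ exceeds $F$ by an inverse-polynomial margin. We show that such a margin always yields an efficient injection, and that a much smaller margin does not.

\begin{theorem}[Wide and narrow margins]\label{thm:margins}
Fix $C,\varepsilon>0$, and let $P$ and $P'$ range over $n$-element posets.
\begin{enumerate}
\item On the pairs with $\ext(P')\ge(1+n^{-C})\ext(P)$, the linear extensions of $P$ embed efficiently in those of $P'$.
\item If the same holds on the pairs with $\ext(P')\ge(1+2^{-n^\varepsilon})\ext(P)$, then the polynomial hierarchy collapses.
\end{enumerate}
\end{theorem}

The same principle applies to the XYZ inequality and to the log-concavity of the numbers of forests in a graph (Corollary~\ref{cor:others}).

\subsection{Structure of the paper}

Section~\ref{sec:general} turns approximate counting into injections, and Section~\ref{sec:pinned} shows how to count approximately in the presence of pins. In Section~\ref{sec:reduction}, we combine these tools to deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:stability}. The proof of the latter occupies Section~\ref{sec:stability}. Theorem~\ref{thm:margins} and the other applications appear in Section~\ref{sec:margins}, and Section~\ref{sec:conclusion} lists open problems.

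\subsection{Conventions and notation}

We write linear extensions as words $\sigma_1\cdots\sigma_n$ with smaller elements first. An \textit{extension} of a poset with pins is a linear extension that respects them. Let $D(y)$ and $U(y)$ be the sets of elements strictly below and strictly above $y$. An \textit{ideal} is a downward closed set. We write $I+w$ and $I-w$ for adding and removing one element, and $I\lessdot I'$ means that $I'=I+w$ for some $w\notin I$.

An \textit{FPRAS} for a counting problem is a randomized algorithm that, with probability at least $3/4$, computes the count within a factor of $1+\eta$ in time polynomial in the input length and $1/\eta$. For posets without pins, $\ext(P)$ has an FPRAS, and one can sample linear extensions within total variation distance $\eta$ of uniform in time polynomial in $n$ and $1/\eta$ \cite{BW,KK}.

\section{A general construction of injections}\label{sec:general}

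We consider families $W_\xi$ in which membership can be tested in polynomial time. The words in $W_\xi$ have a common length, and this length and the size of the alphabet are polynomial in $|\xi|$. Such a family is \textit{approximable} if there is an FPRAS for the number $c(p)$ of words in $W_\xi$ that begin with a given prefix $p$. Products of two approximable families are approximable. So are disjoint unions of polynomially many sets from one approximable family.

The following construction is arithmetic coding with approximate probabilities. This device was used for data compression by Trevisan, Vadhan, and Zuckerman \cite{TVZ}; see also Goldberg and Sipser \cite{GS}.

\begin{proposition}\label{prop:coding}
Let $V_\xi$ and $W_\xi$ be approximable, and let $K\ge1$ be a polynomial in $|\xi|$. On the instances with $|W_\xi|\ge(1+1/K)|V_\xi|$, the set $V_\xi$ embeds efficiently in $W_\xi$.
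\end{proposition}

\begin{proof}
Let $\ell\ge 1$ bound the word lengths, and set $\eta=1/(4\ell K)$, so that $(1+\eta)^{2\ell}\le1+1/K$. Suppose first that, for each family, we can evaluate a fixed rational-valued function $\tilde c$ with $c(p)\le\tilde c(p)\le(1+\eta)c(p)$ for all $p$. Then we can detect whether $V_\xi$ is empty, so assume that it is not.

Assign the interval $[0,1)$ to the empty prefix. Recursively split the interval of $p$ into half-open intervals, one for each letter $b$ in alphabetical order, with lengths proportional to $\tilde c(pb)$. Each proportion is within a factor of $1+\eta$ of $c(pb)/c(p)$. Hence the words of $W_\xi$ partition $[0,1)$ into intervals of length at most $(1+\eta)^\ell/|W_\xi|$. Similarly, the words of $V_\xi$ partition it into intervals of length at least $(1+\eta)^{-\ell}/|V_\xi|$. So no $W$-interval is longer than any $V$-interval. In polynomial time, we can find the interval of a word, as well as the word whose interval contains a given rational.

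Send $v\in V_\xi$ to the word of $W_\xi$ whose interval contains the left endpoint of the interval of $v$. A $W$-interval contains at most one such endpoint, so this map is injective. To invert it at a word with interval $[y,y')$, find the $V$-interval containing $y$. One of its two endpoints is the least $V$-endpoint that is at least $y$. There is a preimage exactly when this point is smaller than $y'$, and then the point determines the preimage.

It remains to supply $\tilde c$. Take the median of polynomially many runs of the FPRAS and rescale it. This makes the failure probability at most $2^{-q(L)}$ for any chosen polynomial $q$. There are only exponentially many pairs $(\xi,p)$ with $|\xi|=L$. By the union bound, all but a $2^{-L}$ fraction of the random strings work for all of these pairs at once.

Finally, the FPRAS solves the promise problem of distinguishing $c(p)<y$ from $c(p)\ge(1+\eta')y$. If $\derand$, then this problem has a deterministic algorithm. Run it for $y=(1+\eta')^j$ with $j=-1,0,1,\ldots$, until it first reports that $c(p)$ is small. This detects whether $c(p)=0$ and otherwise locates $c(p)$ within a factor of $(1+\eta')^2$. Take $\eta'=\eta/3$.
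\end{proof}

\section{Posets with pins}\label{sec:pinned}

\subsection{The elements preceding $x$}\label{sec:prefixes}

We begin by showing that a possible first element is never very unlikely.

\begin{lemma}\label{lem:atom}
Consider a poset with at most $n$ elements and at most one pin. If $w$ comes first in some extension, then it comes first in at least an $n^{-2}$ fraction of the extensions.
\end{lemma}

\begin{proof}
Let $z$ be the pinned element, if there is one. We may assume that $w\ne z$. Given an extension $\sigma$ in which $w$ does not follow $z$, move $w$ to the front.

Now suppose that $w$ follows $z$ in $\sigma$. Then $w\notin D(z)$. Since $w$ precedes $z$ in some other extension, there are more than $|D(z)|$ positions before $z$. Let $y$ be the last entry of $\sigma$ before $z$ that is not in $D(z)$. Move $y$ to just after $z$, and move $w$ to the front.

In both cases, the result is an extension beginning with $w$. We recover $\sigma$ from the old positions of the moved elements, so the map is at most $n^2$-to-one.
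\end{proof}

For the rest of this subsection, $P$ has at most $n$ elements and at least one extension. Either $P$ has no pin, or it has one pinned element $z>x$, in position $c$.

A set $I$ is \textit{admissible} if it is the set of elements preceding $x$ in some extension. Recall that, in the absence of pins, an element $y$ can occupy every position from $|D(y)|+1$ to $|P|-|U(y)|$. It follows that $I$ is admissible exactly when it is an ideal, $D(x)\subseteq I$, $x\notin I$, and (if there is a pin) $|I\cup D(z)|\le c-1$.

Let $I^c$ be the poset $P\setminus(I+x)$ with the inherited pin. Define
\[
\alpha(I)=\ext(I),\qquad\beta(I)=\#\{\text{extensions of }I^c\},\qquad\mu(I)=\alpha(I)\beta(I).
\]
Thus $N_b$ is the sum of $\mu(I)$ over the admissible sets of size $b-1$. Classifying extensions by their last or first entry gives the following bounds, where the sums run over admissible sets:
\begin{equation}\label{eq:sub}
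\sum_{I'\lessdot I}\alpha(I')\le\alpha(I),\qquad\sum_{I'\gtrdot I}\beta(I')\le\beta(I).
\end{equation}

\begin{lemma}\label{lem:admissible}
Let $I$ and $I'$ be admissible.
\begin{enumerate}
\item If $I\not\subseteq I'$, then $I-w$ is admissible for some $w\in I\setminus I'$.
\item If $|I|<|I'|$, then $I+w$ is admissible for some $w\in I'\setminus I$.
\item If $I\lessdot I'$, then $\alpha(I)\ge n^{-2}\alpha(I')$ and $\beta(I')\ge n^{-2}\beta(I)$.
\item The integers $b$ with $N_b>0$ form an interval, and consecutive nonzero values of $N_b$ are within a factor of $n^2$ of each other.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), remove a maximal element of $I\setminus I'$.

For (2), add a minimal element $w$ of $I'\setminus I$. If there is a pin and $I'\setminus I$ meets $D(z)$, then choose $w$ in $D(z)$, so that $I\cup D(z)$ does not change. If $I'\setminus I$ misses $D(z)$, then $I'\cap D(z)\subseteq I$, and hence $|(I+w)\setminus D(z)|\le|I'\setminus D(z)|$.

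Part (3) follows from Lemma~\ref{lem:atom} and its dual. For (4), the interval property follows from (2). Suppose that $N_b,N_{b+1}>0$, and sum $\alpha(I)\beta(I')$ over the admissible pairs $I\lessdot I'$ with $|I'|=b$. By \eqref{eq:sub}, the sum is at most $\min(N_b,N_{b+1})$. By (1)--(3), it is at least $n^{-2}\max(N_b,N_{b+1})$.
\end{proof}

\subsection{Approximate counting}

A random linear extension may respect given pins with exponentially small probability. We correct this by attaching chains. A similar use of log-concavity appears in the mixed volume algorithm of Dyer, Gritzmann, and Hufnagel \cite{DGH}.

\begin{lemma}\label{lem:tilt}
Let $p_0,\ldots,p_m$ be a nonnegative log-concave sequence without internal zeros. Suppose that consecutive nonzero terms are within a factor of $K\in\mathbb N$ and that $p_j>0$. Then there are integers $0\le\ell,\ell'\le Km$ such that the $j$-th term of the sequence
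\[
p_i\binom{i+\ell}{\ell}\binom{m-i+\ell'}{\ell'}\qquad(0\le i\le m)
\]
is at least an $(m+1)^{-2}$ fraction of the sum.
\end{lemma}

\begin{proof}
If $p_j$ is the largest term, take $\ell=\ell'=0$. Otherwise, by symmetry, assume that $p_{j-1}>p_j$. Take $\ell'=0$, and let $\ell$ be least with $p_j(j+\ell)/j\ge p_{j-1}$. Then $1\le\ell\le Km$.

The new sequence is log-concave, so it is nondecreasing up to index $j$. With $\ell-1$ in place of $\ell$, it would be nonincreasing from index $j$ onward. Passing from $\ell-1$ to $\ell$ multiplies the $i$-th term by $(i+\ell)/\ell$. Hence no term exceeds $m+1$ times the $j$-th.
\end{proof}

\begin{proposition}\label{prop:fpras}
There is an FPRAS for the number of extensions of a poset with at most two pins.
\end{proposition}

\begin{proof}
By adding pinned greatest elements, we may assume that there are exactly two pins: $x$ in position $a$ and $z$ in position $c>a$. If $z<x$, then the count is $0$. Otherwise, add the relation $x<z$.

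Form an unpinned poset $P^+$ by adding four chains. They have $\ell_1$ elements below $x$, $\ell_2$ elements between $x$ and $z$, $\ell_3$ elements below $z$, and $\ell_4$ elements above $z$. The only other new relations are those forced by transitivity. Consider a linear extension of $P$ with $i$ elements before $x$, $j$ elements between $x$ and $z$, and $h$ elements after $z$. The number of linear extensions of $P^+$ that restrict to it is
\begin{equation}\label{eq:weight}
\binom{i+\ell_1}{\ell_1}\binom{j+\ell_2}{\ell_2}\binom{i+j+1+\ell_1+\ell_2+\ell_3}{\ell_3}\binom{h+\ell_4}{\ell_4}.
\end{equation}

Let $\mathcal E$ be the event that a random linear extension of $P^+$ restricts to one that respects both pins. We claim that, if the count is nonzero, then some polynomially bounded $\ell_1,\ldots,\ell_4$ give $\mathcal E$ inverse-polynomial probability.

Conditionally on $i+j=c-2$, the law of $i$ depends only on $\ell_1$ and $\ell_2$. By Stanley's inequality and Lemmas~\ref{lem:admissible}(4) and~\ref{lem:tilt}, we can choose these lengths so that $i=a-1$ has conditional probability at least $n^{-2}$. Next, apply the same three results to the position of $z$ in the poset with the first two chains attached. This gives $\ell_3$ and $\ell_4$ for which $i+j=c-2$ has inverse-polynomial probability, and the claim follows.

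Now try all of the polynomially many choices of lengths, and estimate $\Pr(\mathcal E)$ for each by sampling. If $\mathcal E$ is never observed, output $0$. Otherwise, keep the choice with the largest estimate, and approximate $\Pr(\mathcal E)\ext(P^+)$. Divide by \eqref{eq:weight}, which is constant on $\mathcal E$.
\end{proof}

\section{From stability to injections}\label{sec:reduction}

\begin{proof}[Proof (Theorem~\ref{thm:stability} implies Theorem~\ref{thm:main})]
Map free pairs to free pairs by the obvious exchanges. Theorem~\ref{thm:stability} gives $F=G-\Delta\le(1-1/K)G$ with $K=34(n+1)^{13}$, so $G\ge(1+1/K)F$. By Proposition~\ref{prop:coding}, it suffices to show that both sets of blocked pairs are approximable.

Whether $x$ can advance or retreat depends only on its neighbor on the relevant side, if there is one. So each set of blocked pairs is a disjoint union of polynomially many products. Each factor consists of the members of some $\cN_b$, possibly with a prescribed element $y$ next to $x$ on a prescribed side.

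To count the words in such a factor with a given prefix, check that the prefix is consistent and delete it. What remains is a poset whose pins are among $x$, $y$, and the original pinned element. If three pins remain, then $x$ and $y$ occupy adjacent positions. The count is $0$ if their order contradicts $P$ or if some element lies strictly between them in $P$. Otherwise, identifying $x$ with $y$ gives a poset with two pins and the same number of extensions. In every case, Proposition~\ref{prop:fpras} applies.
\end{proof}

\section{Bounding the defect from below}\label{sec:stability}

\subsection{The two ends of a poset}

Let $\sigma$ be a uniformly random extension of a poset $M$ with $m\ge2$ elements. Put $s=\sigma_1$. Put $s'=\sigma_2$ if $\sigma_1$ and $\sigma_2$ are incomparable, and put $s'=\sigma_1$ otherwise. If positions $1$ and $2$ are not pinned, then exchanging the first two entries when possible shows that $(s,s')$ and $(s',s)$ have the same law. Define $t=\sigma_m$ and $t'$ in the same way at the other end.

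For real functions $\varphi$ on the possible first elements and $\psi$ on the possible last elements, define
\[
Q_M(\varphi,\psi)=\E\bigl[\varphi(s)\varphi(s')+2\varphi(s)\psi(t)+\psi(t)\psi(t')\bigr].
\]
We abbreviate $\E\varphi(s)$ and $\E\psi(t)$ to $\E\varphi$ and $\E\psi$. Quadratic forms of this kind appear in the combinatorial atlas of Chan and Pak \cite{CPlc}.

\begin{lemma}\label{lem:ends}
If $M$ has no pins, then there is a coupling $\pi$ of the laws of $s$ and $t$ such that, for all $\varphi$ and $\psi$,
\[
(\E\varphi+\E\psi)^2-Q_M(\varphi,\psi)\ge\frac{\Var_\pi\bigl(\varphi(s)+\psi(t)\bigr)}{m-1}.
\]
\end{lemma}

\begin{proof}
Let $w\ne w'$ be minimal, and let $v\ne w$ be maximal. We use the known inequalities \cite{Fis,LP}
\begin{align}
m\ext(M-w)\ext(M-w')&\le(m-1)\ext(M)\ext(M-w-w'),\label{eq:same}\\
m\ext(M-w)\ext(M-v)&\ge(m-1)\ext(M)\ext(M-w-v).\label{eq:opposite}
\end{align}
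For completeness, we derive them from Daykin's inequality $|X||Y|\le|X\wedge Y||X\vee Y|$ for subsets of a distributive lattice \cite{AD}. Work with order-preserving maps $M\to\{0,\ldots,q+1\}$, where all values that we do not specify lie in $\{1,\ldots,q\}$. For \eqref{eq:same}, let the maps in $X$ send $w$ to $0$ and those in $Y$ send $w'$ to $0$. For \eqref{eq:opposite}, specify nothing for $X$, and let the maps in $Y$ send $w$ to $0$ and $v$ to $q+1$. Now let $q\to\infty$, and use that a poset $S$ has $(1+o(1))\ext(S)q^{|S|}/|S|!$ order-preserving maps to $\{1,\ldots,q\}$.

Consider the symmetric matrix with entries
\[
(m-1)\Pr(s=w,\,s'=w')-m\Pr(s=w)\Pr(s=w').
\]
Its off-diagonal entries are nonnegative by \eqref{eq:same}, and row $w$ sums to $-\Pr(s=w)$. The bound $2\varphi(w)\varphi(w')\le\varphi(w)^2+\varphi(w')^2$ therefore gives
\[
(m-1)\E[\varphi(s)\varphi(s')]\le m(\E\varphi)^2-\E\varphi^2.
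\]
The same holds for $\psi$. Next, define
\[
\pi(w,v)=m\Pr(s=w)\Pr(t=v)-(m-1)\Pr(s=w,\,t=v).
\]
This is nonnegative by \eqref{eq:opposite} (trivially so when $w=v$), and it has the correct marginals. It also satisfies
\[
(m-1)\E[\varphi(s)\psi(t)]=m\,\E\varphi\,\E\psi-\E_\pi[\varphi\psi].
\]
Adding these relations gives $(m-1)Q_M(\varphi,\psi)\le m(\E\varphi+\E\psi)^2-\E_\pi(\varphi+\psi)^2$, which is the claim.
\end{proof}

\subsection{Flows on admissible sets}\label{sec:flows}

We now pass from the ends of a poset to its middle. The argument is a discrete analogue of the proofs of Brunn--Minkowski inequalities by the Bochner and Reilly formulas; compare \cite{KM,SvHb}.

Return to the setting of Section~\ref{sec:prefixes}. Assume that $a\ge2$ and $N_{a+1}>0$, so that $c\ge a+2$ if there is a pin. Let $\cA$, $\cB$, and $\cC$ be the families of admissible sets of sizes $a-2$, $a-1$, and $a$. The letters $A$, $B$, and $C$ denote their members.

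Form a graph on $\cA\cup\cB\cup\cC$ by joining each pair $I\lessdot I'$ with an edge of conductance $\alpha(I)\beta(I')$. This graph is connected. Indeed, Lemma~\ref{lem:admissible}(2) gives every vertex outside of $\cC$ an upper neighbor, and parts (1) and (2) of that lemma connect any two members of $\cC$.

Given a real function $u$ on the vertices, put $f(I,I')=u(I')-u(I)$ and
\[
X(I)=\sum_{I'\gtrdot I}\frac{\beta(I')}{\beta(I)}f(I,I'),\qquad
Y(I)=\sum_{I'\lessdot I}\frac{\alpha(I')}{\alpha(I)}f(I',I),
\]
where the sums run over neighbors in the graph. Then $\mu X$ is the current leaving a vertex upward, and $\mu Y$ is the current entering it from below. Hence
\begin{equation}\label{eq:balance}
\sum_{\cA}\mu X=\sum_{\cB}\mu Y,\qquad\sum_{\cB}\mu X=\sum_{\cC}\mu Y.
\end{equation}
The Laplacian of a connected graph maps onto the functions with sum zero. So we can choose $u$ to make $X-Y$ equal to any prescribed function $g$ with $\sum\mu g=0$.

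For a maximal element $v$ of $C$, let $\psi_C(v)=f(C-v,C)$ if $v\notin D(x)$, and let $\psi_C(v)=0$ otherwise. For a possible first element $w$ of $A^c$, let $\varphi_A(w)=f(A,A+w)$ if $w\notin U(x)$, and let $\varphi_A(w)=0$ otherwise. Then
\[
\E\psi_C=Y(C),\qquad\E\varphi_A=X(A).
\]

A \textit{path} is a triple $A\lessdot B\lessdot C$. Let $\bar B$ be the other admissible set between $A$ and $C$ if the two elements of $C\setminus A$ are incomparable, and let $\bar B=B$ otherwise. For a function $Z$ on paths, write
\[
\langle Z\rangle=\sum_{A\lessdot B\lessdot C}\alpha(A)\beta(C)Z(A,B,C).
\]
This sum is unchanged by exchanging $B$ and $\bar B$. Since $f$ is a gradient, we may define
\begin{equation}\label{eq:h}
h=f(B,C)-f(A,\bar B)=f(\bar B,C)-f(A,B),\qquad H=\langle h^2\rangle.
\end{equation}

Finally, given $\sigma\in\cN_{a+1}$, let $C$ be the set of entries before $x$, and put $v=\sigma_a$ and $v'=\sigma_{a-1}$. Write $\psi(\sigma)=\psi_C(v)$. We distinguish four types of $\sigma$:
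\begin{enumerate}
\item $v,v'\notin D(x)$;
\item $v\notin D(x)$ and $v'\in D(x)$, with $v'<v$;
\item $v\in D(x)$;
\item $v\notin D(x)$ and $v'\in D(x)$, with $v$ and $v'$ incomparable.
\end{enumerate}
Each path corresponds to exactly $\alpha(A)\beta(C)$ extensions of type (1). Let $R$ be the sum of $\psi(\sigma)^2$ over the extensions of type (2).

\begin{lemma}\label{lem:flow}
For every $u$, we have
\[
\sum_{\cC}\mu(C)Q_C(0,\psi_C)+\sum_{\cA}\mu(A)Q_{A^c}(\varphi_A,0)\ge H+R+2\sum_{\cB}\mu XY.
\]
\end{lemma}

\begin{proof}
Expand the first sum over $\cN_{a+1}$. Type (1) contributes $\langle f(B,C)f(\bar B,C)\rangle$, type (2) contributes $R$, and the other types contribute $0$. In the same way, the second sum equals $\langle f(A,B)f(A,\bar B)\rangle$ plus a sum of squares. Multiplying the two expressions for $h$ in \eqref{eq:h} gives
\[
H=\langle f(B,C)f(\bar B,C)\rangle+\langle f(A,B)f(A,\bar B)\rangle-2\langle f(A,B)f(B,C)\rangle.
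\]
Grouping the paths by $B$ shows that $\langle f(A,B)f(B,C)\rangle=\sum_{\cB}\mu XY$.
\end{proof}

\subsection{Proofs}

We apply Lemma~\ref{lem:flow} twice, first at the pinned element and then at $x$. The first application gives a substitute for Lemma~\ref{lem:ends} in a poset with one pin.

\begin{lemma}\label{lem:pinned}
Let $J$ have at most $n$ elements, one pinned element in a position at least $3$, and at least one extension. Then every $\varphi$ satisfies
\[
(\E\varphi)^2-Q_J(\varphi,0)\ge\frac{\theta^2}{8n},\qquad\text{where }\theta=\min_w|\varphi(w)-\E\varphi|
\]
and $w$ ranges over the possible first elements.
\end{lemma}

\begin{proof}
Both sides are unchanged by adding a constant to $\varphi$, so assume that $\E\varphi=0$. Use Section~\ref{sec:flows} for $J$ with its pin released. The formerly pinned element plays the role of $x$, and $a+1$ is its prescribed position. The extensions of the pinned poset $J$ then form the set $\cN_{a+1}$.

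For $I\in\cB\cup\cC$, let $\bar\varphi(I)$ be the mean of $\varphi(\sigma_1)$ over the linear extensions $\sigma$ of $I$. Then $\sum_{\cC}\mu\bar\varphi=0$. So, for a suitable constant $\kappa$, we can choose $u$ with
\[
X=0\text{ on }\cA,\qquad X-Y=\bar\varphi+\kappa\text{ on }\cB,\qquad Y=-\bar\varphi\text{ on }\cC.
\]
(The families $\cA$ and $\cB$ may be empty.) By \eqref{eq:balance}, we have $\sum_{\cB}\mu X=0$. Define
\[
S_{\cC}=-\sum_{\cC}\mu(C)Q_C(\varphi,\psi_C),\qquad S_{\cA}=-\sum_{\cA}\mu(A)Q_{A^c}(\varphi_A,0).
\]
In both sums, the means that appear in Lemma~\ref{lem:ends} vanish. We also have $|\varphi(s)+\psi_C(t)|\ge(\theta-|\psi_C(t)|)_+$. That lemma and \eqref{eq:sub} therefore give
\begin{equation}\label{eq:local}
nS_{\cC}\ge\sum_{\sigma\in\cN_{a+1}}(\theta-|\psi(\sigma)|)_+^2,\qquad
nS_{\cA}\ge\langle f(A,B)^2\rangle.
\end{equation}

Expanding $Q_C(\varphi,\psi_C)$ gives
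\[
-S_{\cC}=N_{a+1}Q_J(\varphi,0)+2\sum_{\cB}\mu\bar\varphi X+\sum_{\cC}\mu(C)Q_C(0,\psi_C).
\]
Moreover, $\sum_{\cB}\mu X(Y+\bar\varphi)=\sum_{\cB}\mu X(X-\kappa)=\sum_{\cB}\mu X^2\ge0$. Hence Lemma~\ref{lem:flow} yields
\begin{equation}\label{eq:pinned}
-N_{a+1}Q_J(\varphi,0)\ge S_{\cC}+S_{\cA}+H+R.
\end{equation}

Exchanging $v$ and $v'$ injects type (4) into type (3). So at least half of the members of $\cN_{a+1}$ have one of the first three types. By \eqref{eq:h} and \eqref{eq:local}, the sum of $\psi(\sigma)^2$ over these members is
\[
\langle f(B,C)^2\rangle+R\le2H+2nS_{\cA}+R.
\]
Summing the inequality $\theta^2\le2(\theta-|\psi(\sigma)|)_+^2+2\psi(\sigma)^2$ over the same members gives
\[
\tfrac12N_{a+1}\theta^2\le2nS_{\cC}+4H+4nS_{\cA}+2R\le4n(S_{\cC}+S_{\cA}+H+R).
\]
Together with \eqref{eq:pinned}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
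Since $G=\Delta+F$, it suffices to bound $F$. If $N_{a-1}N_{a+1}=0$, then $F=0$, so assume that both factors are positive.

If there is no pin, add a greatest element pinned in the last position. If there is a pin, then its position differs from $a$ by at least $2$. After passing to the dual if necessary, we have a pinned element $z$ in position $c\ge a+2$. Adding the relation $x<z$ changes none of $\cN_{a-1}$, $\cN_a$, and $\cN_{a+1}$. From now on, $n$ denotes the size of the resulting poset, which has at most one new element. We show that $F\le33n^{13}\Delta$.

\smallskip
\textit{Step 1: the flow.} By Lemma~\ref{lem:admissible}(4), we have $N_a>0$. Let $\lambda=N_{a+1}/N_a$. For a suitable constant $\kappa$, choose $u$ with
\[
X=\lambda\text{ on }\cA,\qquad X-Y=\kappa\text{ on }\cB,\qquad Y=1\text{ on }\cC.
\]
By \eqref{eq:balance}, the $\mu$-weighted means of $X$ and $Y$ on $\cB$ are $\lambda$ and $\lambda N_{a-1}/N_a$. These two functions differ by a constant, so their covariance is nonnegative. Thus $\sum_{\cB}\mu XY\ge\lambda^2N_{a-1}$. Define
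\[
S_{\cC}=\sum_{\cC}\mu(C)\bigl(1-Q_C(0,\psi_C)\bigr),\qquad
S_{\cA}=\sum_{\cA}\mu(A)\bigl(\lambda^2-Q_{A^c}(\varphi_A,0)\bigr).
\]
Lemma~\ref{lem:flow} now gives
\begin{equation}\label{eq:total}
S_{\cC}+S_{\cA}+H\le N_{a+1}-\lambda^2N_{a-1}=\frac{\lambda\Delta}{N_a}=:T.
\end{equation}
Here $S_{\cC}\ge0$ by Lemma~\ref{lem:ends}. Also, $S_{\cA}\ge0$ by Lemma~\ref{lem:pinned}, because the pin of $A^c$ is in position $c-a+1\ge3$.

\smallskip
\textit{Step 2: extensions in which $x$ cannot retreat.} Let $F_+$ be the number of such extensions in $\cN_{a+1}$. They are exactly the extensions of type (3), on which $\psi$ vanishes. Since $\E\psi_C=1$, Lemma~\ref{lem:ends} and \eqref{eq:sub} give
\[
nS_{\cC}\ge\sum_{\sigma\in\cN_{a+1}}(\psi(\sigma)-1)^2\ge F_++\langle(f(B,C)-1)^2\rangle.
\]
Using \eqref{eq:h} and \eqref{eq:total}, we obtain
\begin{equation}\label{eq:retreat}
F_+\le nT,\qquad\langle(f(A,B)-1)^2\rangle\le2H+2nS_{\cC}\le2nT.
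\end{equation}

\smallskip
\textit{Step 3: extensions in which $x$ cannot advance.} Let $F_-$ be the number of such extensions in $\cN_{a-1}$. Then $F_-=\sum_{\cA}\mu(A)b(A)$, where $b(A)$ is the probability that an extension of $A^c$ begins with an element of $U(x)$. Put
\[
r(A)=\max_{B\gtrdot A}|f(A,B)-1|,\qquad\theta(A)=\min_w|\varphi_A(w)-\lambda|.
\]
By Lemma~\ref{lem:admissible}, every edge $A\lessdot B$ lies on a path with $\beta(C)\ge n^{-4}\beta(A)$. So \eqref{eq:retreat} and Lemma~\ref{lem:pinned} give, respectively,
\begin{equation}\label{eq:errors}
\sum_{\cA}\mu r^2\le2n^5T,\qquad\sum_{\cA}\mu\theta^2\le8nT.
\end{equation}

Fix $A$ with $b=b(A)>0$. Since $A$ has an upper neighbor, we also have $b<1$. Lemma~\ref{lem:atom} then shows that $b$ and $1-b$ are both at least $n^{-2}$. The function $\varphi_A$ has mean $\lambda$, vanishes on $U(x)$, and is within $r$ of $1$ elsewhere. Hence $|\lambda-(1-b)|\le r$. It follows that $|\varphi_A-\lambda|$ is at least $1-b-r$ on $U(x)$ and at least $b-2r$ elsewhere. Thus $\theta+2r\ge n^{-2}$ whenever $b>0$. By \eqref{eq:errors},
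\[
F_-\le n^4\sum_{\cA}\mu\,(2\theta^2+8r^2)\le32n^9T.
\]

\smallskip
\textit{Step 4: blocked pairs.} Lemma~\ref{lem:admissible}(4) gives $N_{a\pm1}\le n^2N_a$. Therefore
\[
F\le F_+N_{a-1}+N_{a+1}F_-\le33n^{11}N_aT=33n^{11}\lambda\Delta\le33n^{13}\Delta.\qedhere
\]
\end{proof}

\section{Wide and narrow margins}\label{sec:margins}

We first prove Theorem~\ref{thm:margins}. Its second part uses the posets of Kravitz and Sah in the manner of \cite{CPaf}.

\begin{proof}[Proof of Theorem~\ref{thm:margins}]
The linear extensions with a given valid prefix correspond to the linear extensions of the remaining poset. So linear extensions form an approximable family, and (1) follows from Proposition~\ref{prop:coding}.

For (2), we show that the assumption puts the statement $\ext(P)=m$ in $\Sigma_2^{\mathsf p}$. Place a two-element antichain above $P$ to obtain $P_0$, so that $\ext(P_0)=2\ext(P)$. By \cite{KS}, there are posets $P_\pm$ of width at most $2$ and of size polynomial in $\log(2m+1)$ with $\ext(P_\pm)=2m\pm1$. Guess these posets, and check their counts by dynamic programming. Add chains on top so that all three posets have the same size $n$, which is polynomially bounded and satisfies $2^{n^\varepsilon}\ge2m$.

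If $\ext(P)=m$, then the pairs $(P_-,P_0)$ and $(P_0,P_+)$ have the required margin, so polynomial-size circuits compute injections for both. Guess the circuits. One universal quantifier checks that they send linear extensions injectively to linear extensions. Conversely, such circuits prove that $2m-1\le2\ext(P)\le2m+1$, which forces $\ext(P)=m$.

Computing $\ext$ is $\SP$-hard \cite{BW}. Guessing and verifying all oracle answers therefore gives $\mathsf P^{\SP}\subseteq\Sigma_2^{\mathsf p}$. By Toda's theorem \cite{Tod}, the class on the left contains the polynomial hierarchy.
\end{proof}

Pak \cite{Pak} also asks whether the following two defects are in $\SP$. For both, the necessary margin is already known. The first is the defect of Shepp's XYZ inequality \cite{She}. In its statement, $\ext(P;\,\cdot\,)$ counts the linear extensions that satisfy the listed conditions.

\begin{corollary}\label{cor:others}
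The following functions are in $\SP/\mathrm{poly}$, and they are in $\SP$ if $\derand$:
\begin{enumerate}
\item $\ext(P)\ext(P;x<y,\,x<z)-\ext(P;x<y)\ext(P;x<z)$, for distinct $x,y,z\in P$;
\item $I_j^2-I_{j-1}I_{j+1}$, where $j\ge1$ and $I_j$ is the number of $j$-edge forests in a graph.
\end{enumerate}
\end{corollary}

\begin{proof}
The first function equals
\[
\ext(P;x<y,\,x<z)\ext(P;y<x,\,z<x)-\ext(P;y<x<z)\ext(P;z<x<y).
\]
The subtracted product vanishes unless $\{x,y,z\}$ is an antichain. For an antichain, Fishburn \cite{Fis} proved that it is at most $\left(\frac{n-1}{n+1}\right)^2$ times the first product. Both products count approximable families.

For the second function, we have $I_j^2\ge(1+1/j)I_{j-1}I_{j+1}$ by \cite{HSW}. Encode forests by their indicator words. Every nonzero prefix count is the number of bases of a truncated minor of the graphic matroid, and counting the bases of a matroid has an FPRAS \cite{ALOV}.

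In both cases, Proposition~\ref{prop:coding} completes the proof.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

The injections of Theorem~\ref{thm:main} are efficient, but they depend on numerical estimates and are far from canonical. The main remaining task is to remove the derandomization hypothesis.

\begin{problem}
\textup{Prove unconditionally that $\Delta\in\SP$ for $k\le1$.}
\end{problem}

A deterministic version of Proposition~\ref{prop:fpras} would suffice. It would be even more interesting to find an injection that avoids counting altogether.

We have made no attempt to optimize the exponent in Theorem~\ref{thm:stability}.

\begin{question}
For $k=0$ and $k=1$, how large can $G/\Delta$ be for an $n$-element poset with $\Delta>0$?
\end{question}

Kahn and Saks \cite{KaS} proved that the number of linear extensions in which $y$ comes exactly $a$ places after $x$ is log-concave in $a\ge1$.

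\begin{question}
Do Theorems~\ref{thm:main} and~\ref{thm:stability} have analogues for the Kahn--Saks inequality?
\end{question}

\end{document}
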